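\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cehz}{c_{\mathrm{EHZ}}}
\newcommand{\indfr}{\operatorname{ind}_{\mathrm{FR}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{corollaryB}{Corollary}
\renewcommand{\thecorollaryB}{B.\arabic{corollaryB}}
\newtheorem{theoremC}{Theorem}
\renewcommand{\thetheoremC}{C.\arabic{theoremC}}
\newtheorem*{corollaryD}{Corollary D}

\title[The stable Gromov width of convex domains]{The stable Gromov width of convex domains, higher capacities, and Clarke's duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every convex domain $C\subset\R^{2n}$ the Gromov width of $C\times\R^{2n}$ is at least one fifth of the minimal action of a closed characteristic on $\partial C$. No symmetry or smoothness is assumed, and the constant does not depend on the dimension. More generally, for $C\times\R^{2m}$ with $0\le m\le n$ the ratio is at least $1/(5(n-m+1))$. Without stabilization, this replaces the factor $4n^2$ coming from Viterbo's theorem by $5(n+1)$. As an application, we show that among convex domains with a given systole the ball minimizes every Gutt--Hutchings capacity up to the factor $10$.
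\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A convex domain is a compact convex set with non-empty interior. We use coordinates $(q,p)$ on $\R^{2n}=\R^n\times\R^n$ and the symplectic form
\[
\omega_0=\sum_{j=1}^n dq_j\wedge dp_j .
\]
The Ekeland--Hofer--Zehnder capacity $\cehz(C)$ of a convex domain $C\subset\R^{2n}$ is the least action of a generalized closed characteristic on $\partial C$.

Clarke's duality identifies this number with an isoperimetric constant. The support function of a closed convex set $Z\subset\R^{2n}$, possibly unbounded, is
\[
h_Z(\eta,\xi)=\sup_{(q,p)\in Z}\bigl(\langle\eta,q\rangle+\langle\xi,p\rangle\bigr)\in(-\infty,+\infty].
\]
For a Lipschitz path $\gamma=(r,q):[0,1]\to\R^n\times\R^n$ we define the length and the action by
\[
\ell_Z(\gamma)=\int_0^1h_Z(\dot r,\dot q)\,ds,\qquad \A(\gamma)=\int_0^1\langle q,\dot r\rangle\,ds .
\]
The second component is called $q$ because it will later serve as a position variable. If $\gamma$ is closed, then $\A(\gamma)$ is its symplectic area up to sign, and $\ell_Z(\gamma)$ does not change when $Z$ is translated. By \cite{Cla79}, in the form of \cite[Proposition 2.1]{AO08} (see \cite{AO14} for non-smooth domains), $\cehz(C)$ is the largest number $c$ such that
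\begin{equation}\tag{I}\label{iso}
4c\,|\A(\gamma)|\le \ell_C(\gamma)^2\qquad\text{for every closed }\gamma .
\end{equation}
The absolute value is harmless, since $s\mapsto-\gamma(1-s)$ has the same length and the opposite action.

\medskip
\noindent\textbf{The Gromov width}

Let $B^{2n}(a)=\{\pi|z|^2<a\}$. The Gromov width $c_G(X)$ of a set $X\subset\R^{2n}$ is the supremum of those $a$ for which $B^{2n}(a)$ embeds symplectically into $X$. It is the smallest normalized symplectic capacity, so $c_G(C)\le\cehz(C)$.

For a long time all normalized capacities were expected to agree on convex domains. Haim-Kislev and Ostrover \cite{HO24} disproved this with a convex domain for which $c_G<\cehz$. It remains to decide whether these capacities agree up to a constant independent of the dimension; see \cite[Problem 1.4]{Her98}, \cite[Problem 8]{CHLS07}, \cite[Section 5]{Ost14} and \cite{GO16}. We study the part of this question that requires constructing large balls: is the ratio $\cehz/c_G$ bounded?

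Viterbo \cite{Vit00} proved that any two normalized capacities of a convex domain differ by a factor of at most $4n^2$. Artstein-Avidan, Milman and Ostrover \cite{AMO08} showed that the volume is no obstruction to a dimension-free bound. For centrally symmetric domains, Gluskin and Ostrover \cite{GO16} bounded the cylindrical capacity by $4\cehz$, and showed that linear maps cannot give a dimension-free bound for the Gromov width. Recently, the Gromov width of the Lagrangian product of a centrally symmetric body and its polar was shown to be $4$ in \cite{OAI26}.

Our main result holds for all convex domains. It gives a loss that is linear in the dimension, and each additional factor $\R^2$ lowers that loss until it becomes a universal constant.

\begin{theoremA}
Let $C\subset\R^{2n}$ be a convex domain and let $0\le m\le n$. Then
\[
\frac{\cehz(C)}{5(n-m+1)}\le c_G(C\times\R^{2m})\le\cehz(C).
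\]
\end{theoremA}

The balls in this statement have the full dimension $2n+2m$. We call a normalized capacity $c$, defined in all dimensions, \emph{stable} if $c(Z\times\R^2)=c(Z)$ for all closed convex sets $Z$ with non-empty interior. The two extreme cases of Theorem A read as follows.

\begin{corollaryB}\label{corstable}
Every convex domain $C\subset\R^{2n}$ satisfies
\[
\tfrac15\,\cehz(C)\le c_G(C\times\R^{2n})\le\cehz(C).
\]
Hence $c(C)\ge\frac15\cehz(C)$ for every stable normalized capacity $c$.
\end{corollaryB}

\begin{corollaryB}\label{corlinear}
Every convex domain $C\subset\R^{2n}$ satisfies $\cehz(C)\le5(n+1)\,c_G(C)$.
\end{corollaryB}

We do not prove that $\cehz/c_G$ is bounded for all convex domains without stabilization. Corollary \ref{corstable} shows that, if this ratio is unbounded, no embedding obstruction that survives stabilization can detect it.

\medskip
\noindent\textbf{Gutt--Hutchings capacities}

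Let $c_k^{GH}$ be the capacities of \cite{GH18}, with rational coefficients. Matijevi\'c \cite{Mat24} proved that on convex domains they are minimax values of Clarke's dual functional. That paper works over $\mathbb Z_2$, and the case of arbitrary coefficients is written out in \cite{Deu26}. In particular $c_1^{GH}=\cehz$. For the ball in $\R^{2n}$ one has $c^{GH}_k=\lceil k/n\rceil\,c^{GH}_1$. Up to a universal factor, no convex domain has smaller ratios.

\begin{corollaryB}\label{corGH}
For every convex domain $C\subset\R^{2n}$ and every $k\ge1$,
\[
c_k^{GH}(C)\ge\frac15\Bigl\lceil\frac{k}{2n}\Bigr\rceil\,c_1^{GH}(C)\ge\frac1{10}\Bigl\lceil\frac kn\Bigr\rceil\,c_1^{GH}(C).
\]
\end{corollaryB}

Thus at most $10n$ of these capacities can equal the first one. Over finite fields there is a sharp companion statement, Proposition \ref{propFp}. With $\mathbb Z_2$ coefficients it shows that the systolic $S^1$-index $\max\{k\mid c_k^{GH}=c_1^{GH}\}$ discussed in \cite{Mat24} never exceeds $n$.

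\medskip
\noindent\textbf{Lagrangian slices}

Theorem A follows from two more precise statements. We call a polygonal path $\gamma=(r,q)$ a \emph{chord} if $q(0)=q(1)=0$. For a closed convex set $Z\subset\R^{2N}$ with the origin in its interior, we put
\[
\kappa(Z)=\inf\left\{\frac{\ell_Z(\gamma)^2}{4|\A(\gamma)|}\;\middle|\;\gamma\text{ is a chord and }\A(\gamma)\ne0\right\}.
\]
This is the analogue of the constant in \eqref{iso} relative to the Lagrangian plane $\{q=0\}$. Dual principles of this type were studied by Jin and Lu \cite{JL}. Unlike $\cehz$, the number $\kappa$ depends strongly on the position of the origin.

\begin{theoremC}\label{thmC1}
Let $Z\subset\R^{2N}$ be a closed convex set with the origin in its interior, and assume that the slice $Z\cap\{q=0\}$ is bounded. Then $c_G(Z)\ge\frac15\kappa(Z)$.
\end{theoremC}

\begin{theoremC}\label{thmC2}
Let $Z\subset\R^{2N}$ be a closed convex set with non-empty interior, and let $c>0$ be such that $4c|\A(\gamma)|\le\ell_Z(\gamma)^2$ for all closed polygons $\gamma$. Assume that the image of $Z$ under $(q,p)\mapsto q$ is $B\times\R^{N-d}$ with $B\subset\R^d$ compact. Then
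\[
\sup_{z\in\operatorname{int}Z}\kappa(Z-z)\ge\frac{c}{d+1}.
\]
\end{theoremC}

Theorem \ref{thmC1} also gives a dimension-free bound without stabilization for many domains that have no center of symmetry.

\begin{corollaryD}
Let $C\subset\R^{2n}$ be a convex domain whose image in $\R^{2n}/L$ is centrally symmetric for some Lagrangian subspace $L$. Then $\cehz(C)\le20\,c_G(C)$. This applies to
\begin{enumerate}
\item convex domains invariant under the reflection $(q,p)\mapsto(q,-p)$,
\item Lagrangian products with at least one centrally symmetric factor,
\item the symplectic product of an arbitrary convex domain with its image under this reflection.
\end{enumerate}
\end{corollaryD}

\medskip
\noindent\textbf{Idea of the proofs.}

\begin{itemize}
\item Theorem \ref{thmC1}:
\end{itemize}
Let $A$ be the slice of $Z$ over $q=0$, and let $D$ be a suitable multiple of the polar of $A\cup(-A)$. We first embed a ball into the Lagrangian product $D\times A$. A K\"ahler potential that vanishes to high order at a point produces a large ball, by the mechanism relating Seshadri constants to packings \cite{MP94}. We take as potential a sum of high powers of one holomorphic function composed with real linear forms, and integrate its K\"ahler form along the imaginary directions to obtain momentum coordinates. This idea comes from \cite{OAI26}, where $A$ is symmetric. We use the function $1-e^{-iw}$, for which the momenta are non-negative combinations of the vertices of $A$, up to a lower order error. Thus $A$ need not be symmetric.

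We then move the product into $Z$ by a shear $(q,p)\mapsto(q,p+\nabla f(q))$. The function $f$ is a Ma\~n\'e potential, as in \cite{CIPP98}. It is finite because the quadratic inequality defining $\kappa$ implies a linear one for paths that stay over $D$.

\begin{itemize}
\item Theorem \ref{thmC2}:
\end{itemize}
The length of a chord is an affine function of the position of the origin. By Helly's theorem it is enough to make $d+1$ chords long at the same time. If this were impossible, they could be concatenated to a closed polygon violating the isoperimetric inequality. A related use of Helly's theorem for billiards appears in \cite{BB09}.

\begin{itemize}
\item Theorem A:
\end{itemize}
In suitable linear symplectic coordinates, the projection of $C\times\R^{2m}$ to the position space is bounded in only $n-m$ directions. We apply Theorem \ref{thmC2} with $d=n-m$, and then Theorem \ref{thmC1}.

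\medskip
\noindent\textbf{Outlook.} The strict inequality $c_G<\cehz$ in \cite{HO24} comes from the volume, which gives no constraint after stabilization. One may therefore ask whether $c_G(C\times\R^{2m})$ tends to $\cehz(C)$ as $m\to\infty$. We do not expect the constant $5$ to be optimal.

\section{Symplectic balls in K\"ahler domains}

For a smooth real function $u$ on an open subset of $\mathbb C^N$ we write $\omega_u=\frac i2\partial\bar\partial u$. With $z=x+iy$, we have $\omega_{|z|^2}=\sum dx_j\wedge dy_j$.

\begin{lemma}\label{kahler}
Let $U\subset\mathbb C^N$ be an open neighborhood of the origin and let $G:U\to\mathbb C^M$ be holomorphic, with $|G(z)|=O(|z|^k)$ as $z\to0$ for some $k\ge1$. Put $\tau=|G|^2$ and assume that $\{\tau\le1\}$ is compact. Then, for every $0<a<\pi k$, the ball $B^{2N}(a)$ embeds symplectically into
\[
\bigl(\{\tau<1\},\ \omega_{\tau+|z|^2}\bigr).
\]
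\end{lemma}

\begin{proof}
Fix numbers $a/(\pi k)<b_0<b_1<b_2<1$. Choose a smooth convex increasing function $\chi:\R\to\R$ with $\chi(s)=e^s$ for $s\ge\log b_2$ and $\chi'=b_1$ near $-\infty$. Since $\log\tau$ is plurisubharmonic, $\varphi=\chi(\log\tau)$ is smooth and plurisubharmonic on $\{\tau>0\}$. It equals $\tau$ on $\{\tau\ge b_2\}$, tends to $-\infty$ at the zeros of $\tau$, and satisfies
\begin{equation}\label{pole}
\varphi(z)\le kb_1\log|z|^2+\text{const}\qquad\text{near }0 .
\end{equation}
For $0<\delta\le1$ consider the smooth plurisubharmonic function
\[
\psi_\delta(z)=kb_0\log(|z|^2+\delta)-R .
\]
We fix $R$ so large that $\psi_\delta<\varphi-1$ on the compact set $\{b_2\le\tau\le1\}$ for all $\delta$. By \eqref{pole} and $b_0<b_1$, there is $\rho>0$, independent of $\delta$, such that $\{|z|<\rho\}\subset\{\tau<b_2\}$ and $\psi_\delta>\varphi+1$ on $\{|z|<\rho\}$.

Let $\beta:\R\to\R$ be smooth and convex with $\beta(s)=|s|$ for $|s|\ge1$. The regularized maximum
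\[
u=\tfrac12\bigl(\varphi+\psi_\delta+\beta(\varphi-\psi_\delta)\bigr)
\]
equals $\psi_\delta$ near the zeros of $\tau$, so it extends to a smooth plurisubharmonic function on $\{\tau<1\}$. It equals $\psi_\delta$ on $\{|z|<\rho\}$ and equals $\tau$ outside the compact set $\{\tau\le b_2\}$. The forms
\[
\omega_{(1-s)\tau+su+|z|^2},\qquad s\in[0,1],
\]
are K\"ahler, and their derivative in $s$ has a compactly supported primitive. By Moser's argument, $\omega_{\tau+|z|^2}$ and $\omega_{u+|z|^2}$ are symplectomorphic on $\{\tau<1\}$.

On $\{|z|<\rho\}$ we have $u+|z|^2=F(|z|^2)$, where $F(s)=kb_0\log(s+\delta)+s-R$. There the symplectic form is $d(F'(|z|^2)\lambda_0)$, with $\lambda_0=\frac12\sum(x_jdy_j-y_jdx_j)$. The function $sF'(s)$ has positive derivative, so $z\mapsto\sqrt{F'(|z|^2)}\,z$ is a symplectomorphism from this set onto the standard ball of capacity
\[
\pi\rho^2F'(\rho^2)\ge\pi kb_0\,\frac{\rho^2}{\rho^2+\delta}.
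\]
This exceeds $a$ when $\delta$ is small.
\end{proof}

\section{Lagrangian products with a non-symmetric factor}

Let $A\subset\R^N$ be a convex domain with the origin in its interior. For $t>0$ we define the bounded open convex set
\[
D_t(A)=\{q\in\R^N\mid |\langle a,q\rangle|<t\text{ for all }a\in A\}.
\]
The goal of this section is the following estimate.

\begin{proposition}\label{product}
It holds that $c_G(D_t(A)\times A)\ge2t$.
\end{proposition}

We start in one variable. Let $g(w)=1-e^{-iw}$ with $w=x+iy$. Then
\[
|g(w)|^2=\sigma(x,e^y),\qquad \sigma(x,\rho)=1-2\rho\cos x+\rho^2,\qquad |g'(w)|^2=e^{2y}.
\]
For an integer $k\ge2$ we define the smooth non-negative function
\[
\mu_k(w)=k^2\int_0^{e^y}\sigma(x,\rho)^{k-1}\rho\,d\rho .
\]
It satisfies $\partial_y\mu_k=|(g^k)'|^2\ge0$, and therefore
\begin{equation}\label{onevariable}
\omega_{|g|^{2k}}=dx\wedge d\mu_k .
\end{equation}

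\begin{lemma}\label{momentum}
For all $\varepsilon,c_0>0$ there is $K>0$ such that
\[
\mu_k(w)\le(1+\varepsilon)k\,|g(w)|^{2k}+K
\]
for every $k\ge2$ and every $w=x+iy$ with $\cos x\ge c_0$.
\end{lemma}

\begin{proof}
We split the integral at $\rho_0=2\cos x\cdot\frac{1+\varepsilon}{1+2\varepsilon}$.

For $\rho\ge\rho_0$ we have $\rho\le2(1+\varepsilon)(\rho-\cos x)=(1+\varepsilon)\partial_\rho\sigma$. Hence
\[
k^2\sigma^{k-1}\rho\le(1+\varepsilon)k\,\partial_\rho(\sigma^k),
\]
and the interval $[\rho_0,e^y]$, if it is non-empty, contributes at most $(1+\varepsilon)k|g(w)|^{2k}$.

For $0\le\rho\le\rho_0$ we have $2\cos x-\rho\ge b$, where $b=2c_0\varepsilon/(1+2\varepsilon)$. Thus $0\le\sigma\le1-b\rho\le e^{-b\rho}$, and this range contributes at most
\[
k^2\int_0^\infty e^{-(k-1)b\rho}\rho\,d\rho=\frac{k^2}{(k-1)^2b^2}\le\frac4{b^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
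Dilating one factor of a Lagrangian product by $\lambda>0$ multiplies the Gromov width by $\lambda$, so we may take $t=\pi/2$. If $P$ is a polytope with $A\subset P\subset(1+\varepsilon)A$, then $D_t(P)\times(1+\varepsilon)^{-1}P\subset D_t(A)\times A$. We may therefore assume that $A$ is a polytope, with vertices $a_1,\dots,a_M$.

Put $D=D_{\pi/2}(A)$ and $U=D+i\R^N$. For $z=x+iy\in U$ let
\[
w_j(z)=\langle a_j,x\rangle+i\langle a_j,y\rangle,\qquad \tau_k(z)=\sum_{j=1}^M|g(w_j(z))|^{2k}.
\]
Suppose that $\tau_k(z)\le1$. Then $|g(w_j(z))|\le1$ for all $j$, which means
\begin{equation}\label{lens}
e^{\langle a_j,y\rangle}\le2\cos\langle a_j,x\rangle .
\end{equation}
In particular $\langle a_j,y\rangle\le\log2$ for all $j$. Since the origin is interior to $A$, this confines $y$ to a bounded set independent of $k$. Using \eqref{lens} again, we obtain $\cos\langle a_j,x\rangle\ge c_0$ for all $j$, with $c_0>0$ independent of $k$. Consequently $\{\tau_k\le1\}$ is a compact subset of $U$. Since $g(0)=0$, Lemma \ref{kahler} applies to $G=(g(w_1)^k,\dots,g(w_M)^k)$.

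Consider the map
\[
\Phi_k:U\to D\times\R^N,\qquad \Phi_k(z)=\Bigl(x,\ y+\sum_{j=1}^M\mu_k(w_j(z))\,a_j\Bigr).
\]
By \eqref{onevariable}, $\Phi_k^*\omega_0=\omega_{\tau_k+|z|^2}$. For fixed $x$, the derivative in $y$ of the second component is
\[
I+\sum_j(\partial_y\mu_k)(w_j(z))\,a_ja_j^T,
\]
which is positive definite for all $y\in\R^N$. Hence $\Phi_k$ is injective, so it is a symplectic embedding.

On $\{\tau_k<1\}$ the coefficients $\mu_k(w_j(z))$ are non-negative, and by Lemma \ref{momentum} their sum is at most $(1+\varepsilon)k+MK$. Since $y$ is bounded and the origin is interior to $A$, there is $K'$ independent of $k$ with
\[
\Phi_k(\{\tau_k<1\})\subset D\times\bigl((1+\varepsilon)k+K'\bigr)A .
\]
Lemma \ref{kahler} now gives
\[
c_G(D\times A)\ge\frac{\pi k}{(1+\varepsilon)k+K'} .
\]
Letting $k\to\infty$ and then $\varepsilon\to0$, we obtain $c_G(D\times A)\ge\pi=2t$.
\end{proof}

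\section{Lagrangian sections and Clarke's duality}

In this section we prove Theorem \ref{thmC1}. Let $Z$ be as in that theorem and let
\[
A=\{p\in\R^N\mid(0,p)\in Z\}.
\]
This is a convex domain with the origin in its interior. We write $h=h_Z$ and $\ell=\ell_Z$. All paths are polygonal, so the length of a path is the sum of the values of $h$ on its edges. Neither $\ell$ nor $\A$ changes when a constant is added to the component $r$. We can therefore concatenate two paths whenever their components $q$ match, and both quantities are additive under concatenation.

\begin{lemma}\label{lift}
There is $K>0$ with the following property. For every $\xi\in\R^N$ there is $\eta\in\R^N$ such that $h(\eta,\xi)\le h_A(\xi)$ and $|\eta|\le K|\xi|$.
\end{lemma}

\begin{proof}
Let $j_Z$ be the gauge of $Z$, a finite sublinear function. On the subspace $\{q=0\}$, the linear form $(0,p)\mapsto\langle\xi,p\rangle$ is dominated by $h_A(\xi)j_Z$. By the Hahn--Banach theorem it has an extension $(q,p)\mapsto\langle\eta,q\rangle+\langle\xi,p\rangle$ with the same bound. This is the first inequality. If $Z$ contains the ball of radius $\rho$ about the origin, then $\rho|\eta|\le h(\eta,\xi)\le h_A(\xi)$, which gives the second.
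\end{proof}

Fix a finite number $\kappa$ with $0<\kappa\le\kappa(Z)$, and put
\[
t=\kappa/5,\qquad D=D_t(A).
\]
We say that a path $(r,q)$ \emph{lies over $D$} if $q$ takes values in $D$, and that it \emph{joins} $q(0)$ to $q(1)$.

\begin{lemma}\label{linear}
For every $x\in D$, the number
\[
f(x)=\inf\bigl\{\tfrac12\ell(\gamma)-\A(\gamma)\bigm|\gamma\text{ lies over }D\text{ and joins }0\text{ to }x\bigr\}
\]
is finite.
\end{lemma}

\begin{proof}
For $x\in D$ we have $h_A(\pm x)<t$. By Lemma \ref{lift} we can choose a segment $\gamma_x^+$ joining $0$ to $x$ and a segment $\gamma_x^-$ joining $x$ to $0$, both of length at most $t$. The first one shows that $f(x)<+\infty$. Their concatenation is a chord of length at most $2t$, so
\begin{equation}\label{triangle}
\A(\gamma_x^+)+\A(\gamma_x^-)\ge-t^2/\kappa .
\end{equation}
Let $\beta$ be a path of length at most $2t$ joining $x\in D$ to $x'\in D$. The concatenation of $\gamma_x^+$, $\beta$ and $\gamma_{x'}^-$ is a chord of length at most $4t$. Hence
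\[
\A(\gamma_x^+)+\A(\beta)+\A(\gamma_{x'}^-)\le4t^2/\kappa .
\]
Together with \eqref{triangle} at $x'$ and the identity $5t^2/\kappa=t$, this gives
\begin{equation}\label{piece}
\A(\beta)\le t+\A(\gamma_{x'}^+)-\A(\gamma_x^+).
\end{equation}

Now let $\gamma$ be a path of finite length that lies over $D$ and joins $0$ to $x$. Subdividing edges if necessary, we cut it into at most $\ell(\gamma)/(2t)+1$ pieces of length at most $2t$. We sum \eqref{piece} over the pieces and use $\A(\gamma_0^+)=0$ to get
\[
\A(\gamma)\le\tfrac12\ell(\gamma)+t+\A(\gamma_x^+).
\]
Therefore $f(x)\ge-t-\A(\gamma_x^+)$.
\end{proof}

\begin{proposition}\label{section}
For every $0<t'<t$ there is a smooth function $\tilde f:D_{t'}(A)\to\R$ such that
\[
(x,\nabla\tilde f(x))\in\tfrac12Z\qquad\text{for all }x\in D_{t'}(A).
\]
\end{proposition}

\begin{proof}
Let $x$ and $x+\xi$ belong to $D$, and let $\eta\in\R^N$. Appending the edge $(\eta,\xi)$ to a path ending over $x$, we find
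\begin{equation}\label{dynamic}
f(x+\xi)\le f(x)+\tfrac12h(\eta,\xi)-\langle x+\tfrac12\xi,\eta\rangle .
\end{equation}
Choosing $\eta$ by Lemma \ref{lift} and using that $D$ is bounded, we see that $f$ is Lipschitz.

Let $x$ be a point at which $f$ is differentiable, and let $(\eta,\xi)$ be any vector with $h(\eta,\xi)<\infty$. We apply \eqref{dynamic} to $(s\eta,s\xi)$, divide by $s$ and let $s\downarrow0$. The result is
\[
\langle\eta,x\rangle+\langle\xi,\nabla f(x)\rangle\le\tfrac12h(\eta,\xi).
\]
Since $Z$ is closed and convex, $(x,\nabla f(x))\in\frac12Z$. By Rademacher's theorem this holds for almost every $x\in D$.

Let $\theta\ge0$ be a smooth even function of integral one, with support so small that the convolution $\tilde f=\theta*f$ is defined on $D_{t'}(A)$. Then
\[
(x,\nabla\tilde f(x))=\int\bigl(x-u,\nabla f(x-u)\bigr)\,\theta(u)\,du
\]
is an average of points of $\frac12Z$, and so it belongs to $\frac12Z$.
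\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC1}]
We may assume that $\kappa(Z)>0$. With $\tilde f$ as in Proposition \ref{section}, the symplectic embedding
\[
(q,p)\mapsto(q,\nabla\tilde f(q))+(0,p)
\]
maps $D_{t'}(A)\times\frac12A$ into $\frac12Z+\frac12Z=Z$. Since $D_{t'}(A)=D_{t'/2}(\frac12A)$, Proposition \ref{product} gives $c_G(Z)\ge t'$. This holds for all $t'<\kappa/5$ and all finite $\kappa\le\kappa(Z)$.
\end{proof}

\section{The choice of the Lagrangian slice}

In this section we prove Theorem \ref{thmC2}. After a translation we may assume that the origin is interior to $Z$.

Let $\gamma$ be a chord of finite length. The sum of its edges has the form $(\eta_\gamma,0)$, and subadditivity of $h_Z$ gives
\begin{equation}\label{endpoint}
h_Z(\eta_\gamma,0)\le\ell_Z(\gamma)<\infty .
\end{equation}
The function $\eta\mapsto h_Z(\eta,0)$ is the support function of $B\times\R^{N-d}$. Hence $\eta_\gamma\in\R^d\times\{0\}$, and we regard $\eta_\gamma$ as a vector in $\R^d$. We define the affine function
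\[
L_\gamma:B\to\R,\qquad L_\gamma(b)=\ell_Z(\gamma)-\langle\eta_\gamma,b\rangle .
\]
If $z\in Z$ projects to $b\in B$, then
\begin{equation}\label{affine}
L_\gamma(b)=\ell_{Z-z}(\gamma)\ge0 .
\end{equation}

\begin{lemma}\label{minimax}
Let $\gamma_0,\dots,\gamma_d$ be chords of finite length and action $1$. Then there is $b\in B$ such that
\[
L_{\gamma_i}(b)\ge2\sqrt{c/(d+1)}\qquad\text{for }i=0,\dots,d .
\]
\end{lemma}

\begin{proof}
Let $\lambda_0,\dots,\lambda_d\ge0$ have sum $1$, and put $\eta=\sum\lambda_i\eta_{\gamma_i}$. We concatenate the dilated chords $\lambda_0\gamma_0,\dots,\lambda_d\gamma_d$ and close the resulting path by the edge $(-\eta,0)$. This last edge lies in $\{q=0\}$ and has zero action. We obtain a closed polygon $\gamma$ with
\[
\A(\gamma)=\sum_i\lambda_i^2\ge\frac1{d+1}
\]
and
\[
\ell_Z(\gamma)=\sum_i\lambda_i\ell_Z(\gamma_i)+h_B(-\eta)=\max_{b\in B}\sum_i\lambda_iL_{\gamma_i}(b).
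\]
By the isoperimetric hypothesis, this length is at least $2\sqrt{c/(d+1)}$. The minimax theorem for affine functions on compact convex sets now gives
\[
\max_{b\in B}\min_iL_{\gamma_i}(b)=\min_\lambda\max_{b\in B}\sum_i\lambda_iL_{\gamma_i}(b)\ge2\sqrt{c/(d+1)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC2}]
To each chord $\gamma$ of finite length and action $1$ we associate the compact convex set
\[
\bigl\{b\in B\bigm|L_\gamma(b)\ge2\sqrt{c/(d+1)}\bigr\}\subset\R^d .
\]
By Lemma \ref{minimax}, any $d+1$ of these sets have a common point. By Helly's theorem, they all contain some point $b_0\in B$.

Let $z_0\in Z$ project to $b_0$. For $0<s<1$ the point $sz_0$ is interior to $Z$, and \eqref{affine} gives
\[
\ell_{Z-sz_0}(\gamma)=sL_\gamma(b_0)+(1-s)L_\gamma(0)\ge2s\sqrt{c/(d+1)}
\]
for all these chords. Chords of infinite length keep infinite length after a translation of $Z$. Moreover, the infimum defining $\kappa$ can be restricted to chords of action $1$. Indeed, the quotient is invariant under dilations, and reversing the order of the edges of a chord preserves its length and changes the sign of its action. Hence $\kappa(Z-sz_0)\ge s^2c/(d+1)$, and we let $s\to1$.
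\end{proof}

\section{The Gromov width of stabilized convex domains}

We use the following linear map of $\R^{2m}\times\R^{2m}$:
\begin{equation}\label{coordinates}
(u,v;u',v')\mapsto(Q,P),\qquad Q=(u-u',\,v+v'),\qquad P=\tfrac12(v-v',\,-u-u').
\end{equation}
It is symplectic, since $dQ\wedge dP=du\wedge dv+du'\wedge dv'$.

\begin{proof}[Proof of Theorem A]
Put $c=\cehz(C)$, $d=n-m$ and $N=n+m$.

\textbf{Upper bound:} The image of a closed ball embedded in $C\times\R^{2m}$ lies in $C\times K$ for some convex domain $K\subset\R^{2m}$. A loop in $\R^{2n}\times\{0\}$ has the same length for $C\times K$ as for $C$. Hence \eqref{iso} gives $c_G(C\times K)\le\cehz(C\times K)\le c$.

\textbf{Lower bound:} We write the points of $C\times\R^{2m}$ as $(q',p';u,v;u',v')$, where $(q',p')\in\R^{2d}$, $(q',p';u,v)\in C$ and $(u',v')\in\R^{2m}$. We apply \eqref{coordinates} to the last two pairs and set
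\[
q=(q',Q),\qquad p=(p',P).
\]
This defines a linear symplectomorphism $S$ onto $\R^{2N}$. The closed convex set $Z=S(C\times\R^{2m})$ has three properties.
\begin{enumerate}
\item Its projection to the $q$-space is $B\times\R^{2m}$, where $B\subset\R^d$ is the projection of $C$ to the coordinates $q'$. Indeed, $(u',v')$ is arbitrary.
\item Each slice $Z\cap\{q=\text{const}\}$ is bounded. Indeed, $C$ is bounded, and $(u',v')$ is determined by $(u,v)$ and $Q$.
\item Every closed polygon $\gamma$ satisfies $4c|\A(\gamma)|\le\ell_Z(\gamma)^2$. Indeed, $h_Z=h_{C\times\R^{2m}}\circ S^T$. If $\ell_Z(\gamma)$ is finite, then all edges of $S^T\gamma$ lie in $\R^{2n}\times\{0\}$, where $h_{C\times\R^{2m}}=h_C$. Since $S^T$ is symplectic, the claim follows from \eqref{iso}.
\end{enumerate}
Theorems \ref{thmC1} and \ref{thmC2} therefore apply and give
\[
c_G(C\times\R^{2m})=c_G(Z)\ge\frac15\sup_{z\in\operatorname{int}Z}\kappa(Z-z)\ge\frac{c}{5(d+1)} .\qedhere
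\]
\end{proof}

Corollaries \ref{corstable} and \ref{corlinear} are the cases $m=n$ and $m=0$.

\begin{proof}[Proof of Corollary D]
After an affine symplectic change of coordinates, $L=\{q=0\}$ and the projection $B$ of $C$ to the $q$-space satisfies $B=-B$. The interior of $C$ projects onto the interior of $B$, so we may also assume that the origin is interior to $C$.

Let $\gamma$ be a chord, and close it by the edge $(-\eta_\gamma,0)$. This does not change the action. By symmetry and \eqref{endpoint}, the new edge has length $h_B(-\eta_\gamma)=h_B(\eta_\gamma)\le\ell_C(\gamma)$. Thus \eqref{iso} gives
\[
4\cehz(C)\,|\A(\gamma)|\le4\ell_C(\gamma)^2 .
\]
This means that $\kappa(C)\ge\frac14\cehz(C)$, and Theorem \ref{thmC1} proves the inequality.

In case (1) the projection to the $p$-space is symmetric. In case (2) we project to the symmetric factor. In case (3), if $K$ is the given domain, the coordinates $Q$ from \eqref{coordinates} map the product onto $K-K$.
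\end{proof}

\section{Gutt--Hutchings capacities}

We recall the description of the capacities by Clarke's functional. Let $C\subset\R^{2n}$ be a convex domain with the origin in its interior, and let $J_0$ be the standard complex structure. Let $\Lambda$ be the space of $H^1$-loops $x:\R/\mathbb Z\to\R^{2n}$ with mean zero and symplectic area one, and put
\[
\Psi_C:\Lambda\to\R,\qquad\Psi_C(x)=\frac14\int_0^1h_C(-J_0\dot x(s))^2\,ds .
\]
This functional is invariant under time shifts, and its minimum is $\cehz(C)$.

For a field $\mathbb F$, let $e\in H^2(BS^1;\mathbb F)$ be the Euler class of the universal bundle. The Fadell--Rabinowitz index $\indfr(X;\mathbb F)$ of an $S^1$-space $X$ is the least $j$ such that $e^j$ vanishes in $H^*_{S^1}(X;\mathbb F)$, and is infinite if there is no such $j$. It cannot decrease under equivariant maps. By \cite[Theorem A]{Mat24} and its extension to arbitrary coefficients in \cite{Deu26},
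\begin{equation}\label{clarke}
c_k^{GH}(C;\mathbb F)=\inf\{T>0\mid\indfr(\{\Psi_C<T\};\mathbb F)\ge k\}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{corGH}]
Let $a<\frac15\cehz(C)$. By Corollary \ref{corstable}, the closure of $B^{4n}(a)$ embeds symplectically into the interior of $C\times K$, for some large ball $K\subset\R^{2n}$ centered at the origin. The capacities are monotone under such embeddings, and $c_k^{GH}(B^{4n}(a))=\lceil k/(2n)\rceil a$; see \cite{GH18}.

The map $x\mapsto(x,0)$ sends $\{\Psi_C<T\}$ equivariantly into $\{\Psi_{C\times K}<T\}$. By \eqref{clarke}, this gives the second inequality in
\[
\Bigl\lceil\frac k{2n}\Bigr\rceil a\le c_k^{GH}(C\times K)\le c_k^{GH}(C);
\]
compare the stabilization theorem of \cite{Deu26}. It remains to let $a\to\frac15\cehz(C)$ and to note that $2\lceil k/(2n)\rceil\ge\lceil k/n\rceil$.
\end{proof}

In positive characteristic the sequence of capacities is bounded \cite{CGG26}, and for convex toric domains it was computed in \cite{Deu26}. The next statement shows that, for every convex domain, it reaches its final value no later than it does for the ball.

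\begin{proposition}\label{propFp}
Let $C\subset\R^{2n}$ be a convex domain and let $p$ be a prime. Then
\[
c_k^{GH}(C;\mathbb Z_p)=p\,\cehz(C)\qquad\text{for all }k>n(p-1).
\]
In particular, $c_{n+1}^{GH}(C;\mathbb Z_2)=2c_1^{GH}(C;\mathbb Z_2)$.
\end{proposition}

\begin{proof}
Put $c=\cehz(C)$ and $X=\{\Psi_C<pc\}$. Suppose that $x\in\Lambda$ takes the same value at all the times $j/p$. Then the paths $x_j(s)=x((j+s)/p)$, $0\le j<p$, are closed, and their symplectic areas add up to one. By \eqref{iso} and the Cauchy--Schwarz inequality,
\[
c\le\sum_{j=0}^{p-1}\frac14\int_0^1h_C(-J_0\dot x_j)^2\,ds=\frac1p\Psi_C(x),
\]
so $x\notin X$. Hence the map
\[
x\mapsto\bigl(x(0),x(1/p),\dots,x((p-1)/p)\bigr),
\]
with values in the quotient $W$ of $(\R^{2n})^p$ by the diagonal, has no zeros on $X$. After normalization we obtain a $\mathbb Z_p$-equivariant map from $X$ to the unit sphere of $W$. This sphere is a free $\mathbb Z_p$-manifold of dimension $2n(p-1)-1$. Therefore $e^{n(p-1)}$ vanishes in $H^*(X\times_{\mathbb Z_p}ES^1;\mathbb Z_p)$.

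The circle bundle $X\times_{\mathbb Z_p}ES^1\to X\times_{S^1}ES^1$ has Euler class $\pm pe=0$. By the Gysin sequence it induces an injection in cohomology with $\mathbb Z_p$ coefficients. Thus $\indfr(X;\mathbb Z_p)\le n(p-1)$, and \eqref{clarke} gives the lower bound.

For the upper bound, let $x$ minimize $\Psi_C$. The loop $s\mapsto x(ps)/\sqrt p$ lies in $\Lambda$, has value $pc$, and is fixed by $\mathbb Z_p$. No power of $e$ vanishes in $H^*(B\mathbb Z_p;\mathbb Z_p)$, so every sublevel set containing this loop has infinite index.
\end{proof}

\end{document}
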